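\documentclass[11pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[UKenglish]{babel}
\usepackage[margin=2.54cm]{geometry}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{notation}[theorem]{Notation}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathsf{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\rd}{\,\mathrm{d}}
\newcommand{\I}{\mathrm{i}}
\newcommand{\II}{$\mathrm{II}_1$}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\dom}{dom}
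\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}
\numberwithin{equation}{section}

\begin{document}

\begin{center}
{\LARGE Stopping $E_0$-semigroups on \II\ factors:\\[0.5ex]
the invariance and range of Powers' index}\\[2ex]
{\small Claude. Autonomous unpublished manuscript}
\end{center}

\begin{abstract}\noindent
The Jones projections of an $E_0$-semigroup on a \II\ factor form a
quantum stop time. Stopping the semigroup at this time gives Powers'
boundary representation, and stopping a unitary cocycle gives an
intertwiner. It follows that Powers' index is invariant under cocycle
conjugacy, as is a boundary bimodule, which classifies the free flows.
The values of the index are shown to be exactly $0$, $\infty$ and the
square roots of the finite Jones indices. Every value in $[2,\infty]$
occurs on the hyperfinite factor.
\end{abstract}

{\footnotesize\textit{Key words:} quantum stop time; $E_0$-semigroup;
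cocycle conjugacy; boundary representation; Powers index; Jones index;
free flow.}

{\footnotesize\textit{MSC 2020:} 46L55 (primary); 46L37, 46L53, 46L54
(secondary).}

\section{Introduction}

The study of $E_0$-semigroups on \II\ factors was begun by Powers
\cite{Pow88}, who attached to each of them a boundary representation
and an index. It was continued by Alevras \cite{Ale04} and by Margetts
and Srinivasan \cite{MaS13,MaS17}. On a type~I factor the
corresponding index agrees with that of Arveson \cite{PoP90}, so it
survives perturbation by a cocycle. On a \II\ factor it is a conjugacy
invariant, but its invariance under cocycle conjugacy has been an open
problem; see \cite{MaS13}.

The best results we know of are due to Margetts and Srinivasan. They
separated the Clifford flows of different ranks, and likewise the even
Clifford flows, by combining the boundary representation with a
$C^*$-algebra built from relative commutants \cite{MaS13}. They also
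found uncountable families of examples on hyperfinite factors of types
$\mathrm{II}_\infty$ and $\mathrm{III}_\lambda$ \cite{MaS17}. For the
free flows on $L(\mathbb{F}_\infty)$ the relative commutants are
trivial, and we are aware of no invariant of cocycle conjugacy which
has been shown to distinguish two of these flows.

The method used below comes from the work of Belton and Sinha
\cite{BeS14}, which builds on that of Parthasarathy and Sinha
\cite{PaS87} and Applebaum \cite{App88}. Given a quantum stop time $S$
on Boson Fock space, they stop the CCR flow and its isometric cocycles
by integrating them against $S$. What makes their Riemann sums behave
is that the part of $S$ before time~$t$ commutes with the range of the
flow at time~$t$. An $E_0$-semigroup $\alpha$ on a \II\ factor $M$ has
a canonical spectral measure with this property, given by the Jones
projections of the subfactors $\alpha_t(M)$. The stopped flow
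\[
\alpha_S(x)=\int_{\R_+}\alpha_s(x)\,S(\mathrm{d}s)
\]
turns out to be a multiple of the boundary representation. Cocycles
may be stopped on the normal part of this representation, and this
proves that Powers' index $\ind\alpha$ is invariant under cocycle
conjugacy for every $\alpha$ (Corollary~\ref{cor:inv}).

The flow may be stopped from the right as well as from the left, which
yields an invariant $M$--$M$ bimodule. This bimodule shows that two
free flows are cocycle conjugate only if they have the same rank
(Theorem~\ref{thm:free}). It also ties Powers' index to that of Jones
\cite{Jon83}, with the consequence that
\begin{equation}\label{eqn:range}
\ind\alpha\in\{2\cos(\pi/m):m=2,3,4,\ldots\}\cup[2,\infty].
\end{equation}
Each of these values is attained (Theorem~\ref{thm:range}). Those in
$[2,\infty]$ are attained by pure semigroups on the hyperfinite \II\
factor, which therefore carries a continuum of such semigroups, no two
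of them cocycle conjugate.

\section{The canonical stop time}

\begin{notation}
Throughout, $M$ is a \II\ factor with separable predual and tracial
state $\tau$. It acts on $H:=L^2(M,\tau)$, with trace vector $\Omega$
and conjugation $J$. We write $\|x\|_2:=\|x\Omega\|$ and
$\xi y:=Jy^*J\xi$, and $\dim_M$ denotes the Murray--von~Neumann
dimension. Inner products are linear in the second argument.
\end{notation}

\begin{definition}
An \emph{$E_0$-semigroup} on $M$ is a pointwise ultraweakly continuous
semigroup $\alpha=(\alpha_t)_{t\ge0}$ of normal unital
$*$-endomorphisms, with $\alpha_0$ the identity. It is \emph{pure} if
$\bigcap_t\alpha_t(M)=\C1$. A \emph{cocycle} for $\alpha$ is a strongly
continuous family of unitaries $(u_t)_{t\ge0}$ in $M$ such that
\[
u_{s+t}=u_s\,\alpha_s(u_t)\qquad\text{for all }s,t\ge0,
\]
and then $\beta_t:=u_t\alpha_t(\cdot)u_t^*$ defines a \emph{cocycle
perturbation} of $\alpha$. Two $E_0$-semigroups are \emph{cocycle
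conjugate} if an isomorphism of the underlying factors carries one to a
cocycle perturbation of the other.
\end{definition}

\begin{definition}
Let $\alpha$ be an $E_0$-semigroup on $M$. As $\tau\circ\alpha_t=\tau$,
setting $\Gamma_tx\Omega:=\alpha_t(x)\Omega$ gives a strongly
continuous semigroup of isometries which commute with $J$ and satisfy
$\alpha_t(x)\Gamma_t=\Gamma_tx$. By Cooper's theorem \cite{Coo47},
there is a separable Hilbert space $K$ such that
\begin{equation}\label{eqn:wold}
H=H_\infty\oplus L^2(\R_+;K),
\end{equation}
where $\Gamma_t$ is unitary on $H_\infty$ and is the right shift on the
second summand.

The \emph{canonical stop time} of $\alpha$ is the spectral measure $S$
on $[0,\infty]$ such that $S(\{\infty\})$ is the projection onto
$H_\infty$ and $S(A)$ is multiplication by $1_A$ on $L^2(\R_+;K)$, for
every Borel set $A\subseteq\R_+$.
\end{definition}

\begin{remark}
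The operator $1-S([0,s])=\Gamma_s\Gamma_s^*$ is the projection onto the
closure of $\alpha_s(M)\Omega$. Since
$\alpha_t(M)\subseteq\alpha_s(M)$ if $s\le t$, it follows that
\begin{equation}\label{eqn:adapt}
S(A)\text{ commutes with }\alpha_t(M)\text{ and }J\alpha_t(M)J
\qquad\text{whenever }A\subseteq[0,t].
\end{equation}
This is the counterpart of the adaptedness required of a quantum stop
time in \cite{PaS87,BeS14}.

The shifts act irreducibly on $L^2(\R_+)$, so an operator on
$L^2(\R_+;K)$ which commutes with every $\Gamma_t$ and $\Gamma_t^*$ has
the form $1\otimes T$. For the same reason, $J$ acts pointwise on
$L^2(\R_+;K)$, by an antiunitary involution $J_K$ of $K$.
\end{remark}

\section{The stopped flow}

\begin{notation}
For $x\in M$ and $\delta>0$, let
$\epsilon_x(\delta):=\sup\{\|\alpha_h(x)-x\|:0\le h\le\delta\}$, and
let
\[
\A:=\{x\in M:\epsilon_x(\delta)\to0\text{ as }\delta\to0\}.
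\]
This is a unital $\alpha$-invariant $C^*$-algebra. It is ultraweakly
dense in $M$, as it contains $t^{-1}\int_0^t\alpha_s(x)\rd s$ for all
$x\in M$ and $t>0$.

Given a locally finite partition $\bt=\{0=t_0<t_1<\cdots\}$ of $\R_+$,
with mesh $|\bt|$, let $S_j:=S\bigl((t_{j-1},t_j]\bigr)$ and
\[
\alpha_{S,\bt}(x):=\sum_j\alpha_{t_j}(x)S_j\qquad\text{for all }x\in M.
\]
By \eqref{eqn:adapt}, $\alpha_{S,\bt}$ is a unital $*$-representation
of $M$ on $L^2(\R_+;K)$. The same notation is used for partitions of a
bounded interval.
\end{notation}

\begin{theorem}\label{thm:stop}
There is a unital $*$-representation $\lambda$ of $\A$ on $K$ such that
\begin{equation}\label{eqn:est}
\|\alpha_{S,\bt}(x)-1\otimes\lambda(x)\|\le\epsilon_x(|\bt|)
\qquad\text{for all }x\in\A.
\end{equation}
If $x\in\A$, $t>0$ and $f\in L^2([0,t];K)$ then
\begin{equation}\label{eqn:fibre}
\bigl(\alpha_t(x)f\bigr)(s)=\lambda\bigl(\alpha_{t-s}(x)\bigr)f(s)
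\qquad\text{for almost all }s\in[0,t].
\end{equation}
The anti-representation $\rho:y\mapsto J_K\lambda(y^*)J_K$ commutes
with $\lambda$, and \eqref{eqn:fibre} holds with $f\alpha_t(x)$ and
$\rho$ in place of $\alpha_t(x)f$ and $\lambda$.
\end{theorem}
\begin{proof}
Let $\bt'$ refine $\bt$, and suppose
$(t'_{k-1},t'_k]\subseteq(t_{j-1},t_j]$. By \eqref{eqn:adapt}, the
range of $S\bigl((t'_{k-1},t'_k]\bigr)$ reduces
$\alpha_{S,\bt}(x)-\alpha_{S,\bt'}(x)$, which acts there as
$\alpha_{t_j}(x)-\alpha_{t'_k}(x)$. Hence
\[
\|\alpha_{S,\bt}(x)-\alpha_{S,\bt'}(x)\|\le\epsilon_x(|\bt|).
\]
Thus $\alpha_{S,\bt}(x)$ converges in norm as $|\bt|\to0$, and the
limit $\alpha_S(x)$ defines a unital $*$-representation of $\A$. Since
\[
\alpha_{b+t}(x)S\bigl((a+t,b+t]\bigr)\Gamma_t
=\Gamma_t\,\alpha_b(x)S\bigl((a,b]\bigr),
\]
the self-adjoint set $\alpha_S(\A)$ commutes with every $\Gamma_t$.
Therefore $\alpha_S=1\otimes\lambda$, and \eqref{eqn:est} holds.

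Now let $\bt$ contain $t$. If $t_j\le t$ then \eqref{eqn:est}, applied
to $\alpha_{t-t_j}(x)$, shows that $\alpha_t(x)$ and
$1\otimes\lambda(\alpha_{t-t_j}(x))$ differ by at most
$\epsilon_x(|\bt|)$ on the range of $S_j$, which reduces both. Letting
$|\bt|\to0$ gives \eqref{eqn:fibre}. The claims about $\rho$ follow on
conjugating by $J$, because $\alpha_{S,\bt}(x)$ commutes with
$J\alpha_{S,\bt}(y^*)J$.
\end{proof}

\begin{remark}
The representation $\lambda$ is Powers' boundary representation. To see
this, let $G$ and $G_0$ be the generators of $(\Gamma_t^*)$ and
$(\Gamma_t)$. The component in $L^2(\R_+;K)$ of a vector $f\in\dom G$
is an $H^1$ function, and $f\mapsto f(0)$ identifies Powers' boundary
space $\dom G/\dom G_0$ with $K$, up to a constant factor in the inner
product. If $x$ lies in the domain of the generator of $\alpha$, which
is norm dense in $\A$, then $x$ preserves $\dom G$ and $\dom G_0$. The
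boundary representation is the induced action $f(0)\mapsto(xf)(0)$. As
$\epsilon_x(t)=O(t)$, it follows from \eqref{eqn:adapt} and
\eqref{eqn:est} that
\[
S([0,t])xf=\alpha_t(x)S([0,t])f+O(t)
=\bigl(1\otimes\lambda(x)\bigr)S([0,t])f+O(t).
\]
Dividing by $\sqrt t$ and letting $t\to0$ gives
$(xf)(0)=\lambda(x)f(0)$.
\end{remark}

\begin{definition}
A vector $\xi\in K$ is \emph{normal} for $\lambda$ if
\[
\sup\{\|\lambda(x)\xi\|:x\in\A,\ \|x\|\le1,\ \|x\|_2\le\delta\}\to0
\qquad\text{as }\delta\to0.
\]
These vectors form a closed subspace $K^\ell$, which is invariant under
$\lambda(\A)$ and under its commutant. By Kaplansky's density theorem,
$K^\ell$ is the largest subspace on which $\lambda$ extends to a normal
representation of $M$; the extension is also denoted by $\lambda$. The
corresponding subspace for $\rho$ is $K^r:=J_KK^\ell$, and the
projections onto $K^\ell$ and $K^r$ commute with $\lambda$, with $\rho$
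and with each other.

The left $M$-module $K^\ell$ is the \emph{boundary module} of $\alpha$,
and \emph{Powers' index} \cite{Pow88,Ale04} is
\[
\ind\alpha:=\dim_MK^\ell.
\]
It is also the dimension of the right module $K^r$. The \emph{boundary
bimodule} of $\alpha$ is $K^b:=K^\ell\cap K^r$, with the actions
$\lambda$ and $\rho$.
\end{definition}

\begin{lemma}\label{lem:key}
Let $t>0$.
\begin{enumerate}
\item[(i)] If $f\in L^2([0,t];K^\ell)$ and $x\in M$ then
\eqref{eqn:fibre} holds, and
$\alpha_{S,\bt}(x)f\to(1\otimes\lambda(x))f$ as $|\bt|\to0$.
\item[(ii)] For $\delta>0$, let $\mathcal{S}_\delta$ be the set of
operators $\sum_ja_jS_j$, where $\bt$ is any partition of $[0,t]$ and
$a_j\in\alpha_{t_j}(M)$ satisfies $\|a_j\|\le1$ and
$\|a_j\|_2\le\delta$. A function $f\in L^2([0,t];K)$ lies in
$L^2([0,t];K^\ell)$ if and only if
\[
\sup\{\|af\|:a\in\mathcal{S}_\delta\}\to0\qquad\text{as }\delta\to0.
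\]
\end{enumerate}
\end{lemma}
\begin{proof}
For (i), choose a bounded sequence $(x_k)$ in $\A$ with
$\|x_k-x\|_2\to0$. Each $\alpha_s$ preserves $\|\cdot\|_2$, so
\eqref{eqn:fibre} passes to the limit, by dominated convergence.
Consequently
\[
\bigl(\alpha_{S,\bt}(x)f\bigr)(s)=\lambda\bigl(\alpha_{t_j-s}(x)\bigr)f(s)
\qquad\text{for almost all }s\in(t_{j-1},t_j],
\]
and the second claim follows since $\|\alpha_h(x)-x\|_2\to0$ as
$h\to0$.

For (ii), and $\xi\in K^\ell$, let
\[
m_\delta(\xi):=\sup\{\|\lambda(x)\xi\|:x\in M,\ \|x\|\le1,\
\|x\|_2\le\delta\}.
\]
This is continuous in $\xi$, is at most $\|\xi\|$ and tends to $0$ with
$\delta$. If $f$ takes values in $K^\ell$ and $a\in\mathcal{S}_\delta$
then, by (i),
\[
\|af\|^2\le\int_0^tm_\delta\bigl(f(s)\bigr)^2\rd s,
\]
so the condition is necessary. Conversely, if $x\in\A$ satisfies
$\|x\|\le1$ and $\|x\|_2\le\delta$ then
$\alpha_{S,\bt}(x)\in\mathcal{S}_\delta$. By \eqref{eqn:est}, the
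condition therefore makes $f$ a normal vector for $1\otimes\lambda$.
The space of such vectors is invariant under $B(L^2(\R_+))\otimes1$, so
it equals $L^2(\R_+;K^\ell)$.
\end{proof}

\begin{lemma}\label{lem:recog}
Let $\lambda_0$ be a normal unital representation of $M$ on $K$.
Suppose that \eqref{eqn:fibre} holds with $\lambda_0$ in place of
$\lambda$, for all $t$ and $f$ and for all $x$ in a set which generates
$M$. Then $K^\ell=K$ and $\lambda=\lambda_0$. The analogous statement
holds for $\rho$.
\end{lemma}
\begin{proof}
For fixed $t$, each side of the assumed identity defines a normal
representation of $M$ on $L^2([0,t];K)$, so the identity holds for all
$x\in M$. If $x\in\A$ then Theorem~\ref{thm:stop} gives
$\lambda(\alpha_h(x))=\lambda_0(\alpha_h(x))$ for almost all $h>0$. Now
let $h\to0$.
\end{proof}

\begin{remark}
The sums $\alpha_{S,\bt}$ are those of \cite[Section~5]{BeS14}, where
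convergence is obtained from the tensor factorisation of Fock space.
Lemma~\ref{lem:key} takes the place of that factorisation. Its second
part describes the normal vectors in terms of the subfactors
$\alpha_s(M)$ alone. A classical relative of this description is the
multiplicity theory for filtrations of Davis and Varaiya \cite{DaV74}.
\end{remark}

\section{Stopped cocycles}

\begin{notation}
Let $u$ be a cocycle for $\alpha$ and let $\beta$ be the perturbed
semigroup. Objects belonging to $\beta$ carry a prime. Let
$W_t:=u_tJu_tJ$, so that $W_tx\Omega=u_txu_t^*\Omega$. For a partition
$\bt$ of $[0,1]$, define operators on $L^2([0,1];K)$ by setting
\[
V_\bt:=\sum_ju_{t_j}Ju_1J\,S_j\qquad\text{and}\qquad
W_\bt:=\sum_jW_{t_j}S_j.
\]
\end{notation}

\begin{theorem}\label{thm:cocycle}
As $|\bt|\to0$, the sums $V_\bt$ and $W_\bt$ converge strongly on
$L^2([0,1];K^\ell)$ and $L^2([0,1];K^b)$, respectively, to unitary
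operators
\[
V_S:L^2([0,1];K^\ell)\to L^2([0,1];K'^\ell)\quad\text{and}\quad
W_S:L^2([0,1];K^b)\to L^2([0,1];K'^b).
\]
Both intertwine $S(A)$ with $S'(A)$ and $1\otimes\lambda(x)$ with
$1\otimes\lambda'(x)$, for all Borel sets $A\subseteq[0,1]$ and all
$x\in M$. Furthermore, $W_S$ intertwines $1\otimes\rho(x)$ with
$1\otimes\rho'(x)$.
\end{theorem}
\begin{proof}
If $s\le1$ then $u_1=u_s\alpha_s(u_{1-s})$, and therefore
\[
u_1\alpha_s(M)u_1^*=u_s\alpha_s(M)u_s^*=\beta_s(M).
\]
Hence $W_1S(A)W_1^*=S'(A)$ for all Borel sets $A\subseteq[0,1]$, and
conjugation by $W_1$ maps $\mathcal{S}_\delta$ onto
$\mathcal{S}'_\delta$, where $t=1$ in Lemma~\ref{lem:key}(ii). By that
lemma, $W_1$ maps $L^2([0,1];K^\ell)$ onto $L^2([0,1];K'^\ell)$. As
$W_1$ commutes with $J$, the same is true with $r$ in place of $\ell$,
and so with $b$.

Next, $u_{t_j}=u_1\alpha_{t_j}(u_{1-t_j}^*)$, so
\begin{equation}\label{eqn:factor}
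V_\bt=W_1C_\bt\quad\text{and}\quad W_\bt=W_1\,C_\bt\,JC_\bt J,
\qquad\text{where }C_\bt:=\sum_j\alpha_{t_j}(u_{1-t_j}^*)S_j.
\end{equation}
Let $f\in L^2([0,1];K^\ell)$. By Lemma~\ref{lem:key}(i) and the cocycle
identity,
\[
(C_\bt f)(s)=\lambda\bigl(\alpha_{t_j-s}(u_{1-t_j}^*)\bigr)f(s)
=\lambda(u_{1-s}^*u_{t_j-s})f(s)
\qquad\text{for almost all }s\in(t_{j-1},t_j].
\]
Since $u_h\to1$ strongly as $h\to0$, the operators $C_\bt$ converge
strongly on $L^2([0,1];K^\ell)$ to the unitary $C$ given by
$(Cf)(s):=\lambda(u_{1-s}^*)f(s)$. Both $C_\bt$ and $C$ restrict to
unitaries on $L^2([0,1];K^b)$, and this space is invariant under $J$.
Thus the limits $V_S=W_1C$ and $W_S=W_1CJCJ$ exist, are unitary and
intertwine $S$ with $S'$.

Finally, \eqref{eqn:factor} shows that $V_\bt S_j=S_j'V_\bt$. Hence, for
all $x\in M$,
\[
V_\bt\,\alpha_{S,\bt}(x)=\sum_ju_{t_j}Ju_1J\,\alpha_{t_j}(x)S_j
=\sum_j\beta_{t_j}(x)\,u_{t_j}Ju_1J\,S_j=\beta_{S',\bt}(x)\,V_\bt,
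\]
and in the same way
$W_\bt\,\alpha_{S,\bt}(x)=\beta_{S',\bt}(x)W_\bt$. Letting $|\bt|\to0$
and applying Lemma~\ref{lem:key}(i) to $\alpha$ and to $\beta$ gives the
claims about $\lambda$. The claim about $\rho$ follows because $W_S$
commutes with $J$.
\end{proof}

\begin{corollary}\label{cor:inv}
A cocycle perturbation of $\alpha$ has the same boundary module and the
same boundary bimodule as $\alpha$, up to unitary equivalence. In
particular, Powers' index is invariant under cocycle conjugacy.
\end{corollary}
\begin{proof}
The unitaries $V_S$ and $W_S$ intertwine the multiplication operators
by $L^\infty[0,1]$, so they are decomposable, with almost every fibre
unitary. Outside a single null set, the fibres satisfy the intertwining
relations of Theorem~\ref{thm:cocycle} for all $x$ in a countable
ultraweakly dense subset of $M$. By normality they do so for all
$x\in M$, and any one such fibre is the required equivalence.
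\end{proof}

\begin{remark}
The sum $W_\bt$ is the one used to stop an isometric cocycle in
\cite[Section~6]{BeS14}. The identity $W_1=W_S(CJCJ)^*$ is a form of
the stopped cocycle relation of \cite[Section~7]{BeS14}, with the
interval $[0,1]$ split at the time $S$.
\end{remark}

\section{Restrictions on the index}

\begin{theorem}\label{thm:quant}
Suppose $d:=\ind\alpha$ is finite and non-zero. Then $K^\ell=K^r=K^b$,
and $\rho(M)$ is a subfactor of Jones index $d^2$ in the commutant of
$\lambda(M)$ on this space. Consequently \eqref{eqn:range} holds for
every $E_0$-semigroup on $M$.
\end{theorem}
\begin{proof}
The commutant $Q$ of $\lambda(M)$ on $K^\ell$ is a \II\ factor, and it
contains the restriction of $\rho(y)$ for every $y\in\A$. Write its
tracial state as $\tr=\sum_i\langle\xi_i,\cdot\,\xi_i\rangle$, where
$\xi_i\in K^\ell$, and let $\varphi:=\tr\circ\rho$, which is a tracial
state on $\A$. For $t>0$, let $f_i:=t^{-1/2}1_{[0,t]}\xi_i$. By
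Theorem~\ref{thm:stop},
\[
\frac1t\int_0^t\varphi\bigl(\alpha_s(y)\bigr)\rd s
=\sum_i\langle f_i,f_i\alpha_t(y)\rangle\qquad\text{for all }y\in\A.
\]
The right-hand side defines a normal state on $M$. This state is
tracial on $\A$, hence on $M$, so it is $\tau$. Letting $t\to0$ shows
that $\varphi=\tau$ on $\A$.

It follows that $\tr(\rho(y)^*\rho(y))=\|y\|_2^2$, so every vector in
$K^\ell$ is normal for $\rho$. Thus $K^\ell\subseteq K^r$, and applying
$J_K$ gives equality. This space has dimension $d$ over $\rho(M)$ and
dimension $1/d$ over $Q$, whence $[Q:\rho(M)]=d^2$. By Jones' theorem
\cite{Jon83}, a finite index is either at least $4$ or equal to
$4\cos^2(\pi/m)$ for some integer $m\ge3$.
\end{proof}

\section{Free and fermionic flows}

\begin{notation}
In the examples which follow, $H$ is realised inside a Fock space over
the half-line and $\Gamma_t$ is the second quantisation of the right
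shift $\theta_t$. The canonical stop time is then the position of the
earliest particle. The decomposition \eqref{eqn:wold} is obtained by
recording this position $s$ and subtracting $s$ from the positions of
the other particles.
\end{notation}

\begin{example}
Let $n\in\{1,2,\ldots,\infty\}$, let $\mathsf{k}$ be the
complexification of a real Hilbert space of dimension $n$ and let $\F$
be the full Fock space over $L^2(\R_+;\mathsf{k})$. For real $h$, let
$x(h)$ be the sum of the left creation and annihilation operators.
These operators generate a copy $M$ of $L(\mathbb{F}_\infty)$, with
$H=\F$, and right multiplication by $x(h)$ is the sum of the right
creation and annihilation operators \cite[Section~2.6]{VDN92}. The
\emph{free flow of rank $n$} is given by
$\alpha_t(x(h))=x(\theta_th)$.
\end{example}

\begin{theorem}\label{thm:free}
The boundary bimodule of the free flow of rank $n$ is the direct sum of
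$n$ copies of the coarse bimodule $H\otimes H$. Two free flows are
cocycle conjugate if and only if they have the same rank.
\end{theorem}
\begin{proof}
Almost every point of $\R_+^k$ has a unique least coordinate. Cutting
each tensor into the part to the left of this coordinate, the
coordinate itself and the part to its right gives a unitary operator
\[
\F\ominus\C\Omega\to L^2(\R_+;\F\otimes\mathsf{k}\otimes\F)
\]
which carries $\Gamma_t$ to the shift. Hence
$K=\F\otimes\mathsf{k}\otimes\F$.

If the earliest particle is at $s<t$ then $x(\theta_th)$ can neither
annihilate it nor create an earlier one. It therefore acts on the fibre
at $s$ as $x(\theta_{t-s}h)\otimes1\otimes1$. Similarly, right
multiplication acts on the third factor only. By Lemma~\ref{lem:recog},
$K^b=K$ is as claimed.

Thus $K^b$ is a normal module for the \II\ factor
$M\mathbin{\overline{\otimes}}M^{\mathrm{op}}$, of dimension $n$. This
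number is unchanged if both actions are composed with an automorphism
of $M$, so Corollary~\ref{cor:inv} completes the proof.
\end{proof}

\begin{example}\label{eg:clifford}
Now let $\F$ be the antisymmetric Fock space over
$L^2(\R_+;\mathsf{k})$, with creation and annihilation operators
$a^\dagger$ and $a$. The operators $a^\dagger(h)+a(h)$, for real $h$,
generate the hyperfinite \II\ factor, with $H=\F$. The shift induces
the \emph{Clifford flow of rank $n$}, which is pure. Here
$K=\mathsf{k}\otimes\F$, and a generator supported after time $t$
anticommutes with the removal of a particle before time $t$. By
Lemma~\ref{lem:recog}, $\lambda$ is the direct sum of $n$ copies of the
standard representation composed with the parity automorphism, so the
index is $n$. This value is known \cite{Pow88,Ale04}, and
Corollary~\ref{cor:inv} recovers the classification of Clifford flows
in \cite{MaS13}.
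\end{example}

\begin{example}
Let $0<\mu\le1/2$ and $\kappa:=(1-\mu)/\mu$. Take $\mathsf{k}=\C^2$ in
the previous example, with orthonormal basis $\{e_+,e_-\}$, and let
\[
w(h):=\sqrt{1-\mu}\,a^\dagger(he_+)+\sqrt\mu\,a(he_-)
\qquad\text{for all real }h\in L^2(\R_+).
\]
This is the Araki--Wyss representation of the canonical anticommutation
relations \cite{ArW64}. The vacuum $\Omega$ is cyclic and separating
for the von~Neumann algebra $P$ which these operators generate.

Give a particle in the state $e_\pm$ the charge $\pm1$. Let $\F_k$ be
the subspace of total charge $k$, and let $P_k$ consist of the
operators in $P$ which raise the charge by $k$. Then $P_k\Omega$ is
dense in $\F_k$, and the vacuum state $\omega$ satisfies the KMS
condition
\begin{equation}\label{eqn:kms}
\omega(xy)=\kappa^k\omega(yx)
\qquad\text{for all }x\in P\text{ and }y\in P_k.
\end{equation}
In particular, $\omega$ is a faithful trace on $M:=P_0$, and $H=\F_0$.
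The algebra $M$ is generated by the operators $w(g)w(h)^*$, and the
shift induces a semigroup $\alpha^\mu$ on it, the
\emph{gauge-invariant CAR flow}.
\end{example}

\begin{theorem}\label{thm:car}
The algebra $M=P_0$ is the hyperfinite \II\ factor, the semigroup
$\alpha^\mu$ is pure and
\[
\ind\alpha^\mu=\kappa+\kappa^{-1}.
\]
Hence no two of the flows $\alpha^\mu$, where $0<\mu\le1/2$, are
cocycle conjugate.
\end{theorem}
\begin{proof}
Fix a real orthonormal basis $(h_i)$ of $L^2(\R_+)$. The charge-zero
polynomials in $w(h_1)$, \ldots, $w(h_k)$ and their adjoints form a
finite-dimensional algebra, and the union of these algebras is dense in
$M$. If $g:=(h_i-h_l)/\sqrt2$, where $i\ne l$, then the unitary
$1-2w(g)w(g)^*\in M$ implements the automorphism which exchanges
$w(h_i)$ and $w(h_l)$. If $z$ is central in $M$, it follows that
$z\Omega$ is fixed by the second quantisation of every finite
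permutation of the basis, so $z\Omega\in\C\Omega$. Thus $M$ is the
hyperfinite \II\ factor. The flow is pure because $H_\infty=\C\Omega$.

Removing the earliest particle from a vector of charge zero leaves one
of charge $\pm1$, so $K=\F_1\oplus\F_{-1}$. The generators of $M$ are
even, and Lemma~\ref{lem:recog} shows that $\lambda$ is the natural
action of $M$ on this space.

The operator $w:=w(h_1)\in P_1$ is a non-zero partial isometry. As $M$
is a factor, there are partial isometries $v_i\in M$ such that
$v_iv_i^*\le w^*w$ and $\sum_iv_i^*v_i=1$. Let $w_i:=wv_i$, so that
$y=\sum_i(yw_i^*)w_i$ for all $y\in P_1$. By \eqref{eqn:kms},
\[
\langle xw_i\Omega,x'w_l\Omega\rangle=\kappa\,\tau(w_lw_i^*x^*x')
\qquad\text{for all }x,x'\in M,
\]
and this vanishes if $i\ne l$. Hence $\F_1\cong\bigoplus_iHw_iw_i^*$ as
a left module, and
\[
\dim_M\F_1=\sum_i\tau(w_iw_i^*)=\kappa^{-1}\sum_i\tau(w_i^*w_i)
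=\kappa^{-1}.
\]
The same argument with $w^*$ in place of $w$ gives
$\dim_M\F_{-1}=\kappa$. The last claim follows from
Corollary~\ref{cor:inv}.
\end{proof}

\section{Braided flows}

\begin{notation}
Fix an integer $m\ge4$ and let $d:=2\cos(\pi/m)$. By \cite{Jon83},
there is an inclusion $N_0\subseteq N_1$ of hyperfinite \II\ factors
with index $d^2$; let $E$ be the trace-preserving conditional
expectation onto $N_0$. By \cite{PiP86}, there is a finite family
$(y_p)$ in $N_1$ such that $x=\sum_py_pE(y_p^*x)$ for all $x\in N_1$
and $\sum_py_py_p^*=d^2$.

Let $B:=N_0\oplus N_1$, with the tracial state $\tau$ which gives the
summands the weights $w_0:=1/(1+d)$ and $w_1:=d/(1+d)$. Let
$\X:=\X_{01}\oplus\X_{10}$, where $\X_{ik}$ is a copy of $L^2(N_1)$ on
which $B$ acts through $N_i$ on the left and through $N_k$ on the
right. The map $x\mapsto x^*$ gives an antiunitary involution $j$ of
$\X$ which exchanges the summands. On the dense subspace
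$\X^\circ:=N_1\oplus N_1$ the $B$-valued inner product is
\[
\langle x,y\rangle_B=w_1^{-1}x^*y\in N_1\ \text{ on }\X_{01}
\qquad\text{and}\qquad
\langle x,y\rangle_B=w_0^{-1}E(x^*y)\in N_0\ \text{ on }\X_{10}.
\]
The vectors $w_1^{1/2}1\in\X_{01}$ and $w_0^{1/2}y_p\in\X_{10}$
together form a finite family $(\xi_p)$ such that
\begin{equation}\label{eqn:basis}
\sum_p\xi_p\langle\xi_p,\xi\rangle_B=\xi\quad\text{for all }
\xi\in\X^\circ\qquad\text{and}\qquad
\sum_p\langle j\xi_p,j\xi_p\rangle_B=d.
\end{equation}

Let $\X_n$ be the $n$th tensor power of $\X$ over $B$, with
$\X_0:=L^2(B)$. By \eqref{eqn:basis}, there is a bounded bimodule map
$v:\X_0\to\X_2$ such that
\[
v1=\sum_p\xi_p\otimes j\xi_p,\qquad
v^*(\xi\otimes\eta)=\langle j\xi,\eta\rangle_B,\qquad
v^*v=d\qquad\text{and}\qquad v_{i+1}^*v_i=v_i^*v_{i+1}=1;
\]
a subscript $i$ indicates action at the tensor positions $i$ and $i+1$.
Finally, choose $z\in\C$ with $z^2=-e^{\I\pi/m}$ and let
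$c:=z+z^{-1}vv^*$.
\end{notation}

\begin{lemma}\label{lem:braid}
The bimodule map $c$ is unitary, $c^2-1$ is invertible and
$c_ic_{i+1}c_i=c_{i+1}c_ic_{i+1}$. For all signs $\varepsilon_1$,
\ldots, $\varepsilon_n$,
\begin{equation}\label{eqn:slide}
v_1^*c_2^{\varepsilon_1}\cdots c_{n+1}^{\varepsilon_n}
=v_{n+1}^*c_n^{-\varepsilon_n}\cdots c_1^{-\varepsilon_1}
\qquad\text{on }\X_{n+2}.
\end{equation}
\end{lemma}
\begin{proof}
The operators $U_i:=v_iv_i^*$ satisfy $U_i^2=dU_i$ and
$U_iU_{i\pm1}U_i=U_i$. Since $z^2+z^{-2}=-d$, expanding the products
gives $c^*c=cc^*=1$ and the braid relation. The spectrum of $c^2$ lies
in $\{z^2,z^{-6}\}$, which does not contain $1$ because $m\ge4$. Next,
\[
v_i^*c_{i+1}^{\varepsilon}=z^{\varepsilon}v_i^*+z^{-\varepsilon}v_{i+1}^*
=v_{i+1}^*c_i^{-\varepsilon}\qquad\text{for }\varepsilon=\pm1.
\]
Applying this for $i=1$, \ldots, $n$ in turn, and commuting
$c_i^{-\varepsilon_i}$ past $c_{i+2}$, \ldots, $c_{n+1}$ at each step,
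gives \eqref{eqn:slide}.
\end{proof}

\begin{definition}
Define unitary involutions $\sigma_1$, \ldots, $\sigma_{n-1}$ on
$L^2(\R_+^n;\X_n)$ by setting
\[
(\sigma_iF)(t):=c_i^{\,\sgn(t_{i+1}-t_i)}
F(t_1,\ldots,t_{i+1},t_i,\ldots,t_n).
\]
The braid relation implies that
$c_i^{\varepsilon}c_{i+1}^{\varepsilon'}c_i^{\varepsilon''}
=c_{i+1}^{\varepsilon''}c_i^{\varepsilon'}c_{i+1}^{\varepsilon}$
whenever $\varepsilon'\in\{\varepsilon,\varepsilon''\}$, and these are
the sign patterns produced by three distinct real numbers. Hence the
$\sigma_i$ generate a representation of the symmetric group. Let
$\Pi_n$ be the projection onto the space $\F_n$ of invariant vectors,
let $\F:=\bigoplus_{n\ge0}\F_n$ and let $\Omega:=1\in\F_0=L^2(B)$.

For real $h\in L^2(\R_+)$ and $\xi=j\xi\in\X^\circ$, define bounded
operators $\ell$ and $r$ by setting
\[
(\ell F)(s,t):=h(s)\,\xi\otimes F(t)\qquad\text{and}\qquad
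(rF)(t,s):=h(s)\,F(t)\otimes\xi.
\]
Let $a^\dagger:=\sqrt{n+1}\,\Pi_{n+1}\ell$ and
$b^\dagger:=\sqrt{n+1}\,\Pi_{n+1}r$ on $\F_n$. Their adjoints on
$\F_{n+1}$ are $a=\sqrt{n+1}\,\ell^*$ and $b=\sqrt{n+1}\,r^*$. The
\emph{left} and \emph{right fields} are
\[
\phi(h,\xi):=a^\dagger+a\qquad\text{and}\qquad\psi(h,\xi):=b^\dagger+b.
\]
They have norm $O(\sqrt{n+1})$ on $\F_n$. As for Boson fields
\cite[Theorem~X.41]{ReS75}, they are therefore essentially self-adjoint
on the finite-particle vectors, and products of their exponentials are
given on such vectors by absolutely convergent power series. Let $M$ be
the von~Neumann algebra generated by the left action of $B$ and the
unitaries $e^{\I\phi(h,\xi)}$.

Restriction to the simplex $\Delta_n:=\{0<t_1<\cdots<t_n\}$, followed
by multiplication by $\sqrt{n!}$, identifies $\F_n$ with
$L^2(\Delta_n;\X_n)$. If $t^i$ denotes $t\in\Delta_{n+1}$ with its
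$i$th entry omitted then, in this picture,
\begin{equation}\label{eqn:simplex}
\begin{aligned}
(a^\dagger F)(t)&=\sum_{i=1}^{n+1}h(t_i)\,c_{i-1}\cdots c_1
\bigl(\xi\otimes F(t^i)\bigr),\\
(b^\dagger F)(t)&=\sum_{i=1}^{n+1}h(t_i)\,c_i\cdots c_n
\bigl(F(t^i)\otimes\xi\bigr).
\end{aligned}
\end{equation}
\end{definition}

\begin{proposition}\label{prp:trace}
The vector $\Omega$ is a cyclic and separating trace vector for $M$.
Right multiplication by $e^{\I\phi(h,\xi)}$ is $e^{\I\psi(h,\xi)}$, and
right multiplication by an element of $B$ is given by the right action
of $B$ on $\F$.
\end{proposition}
\begin{proof}
Let $\ell$ and $a$ be formed from $(h,\xi)$, let $r$ and $b$ be formed
from $(g,\eta)$, and let $F\in\F_n$. Both $a^\dagger b^\dagger F$ and
$b^\dagger a^\dagger F$ equal $\sqrt{(n+1)(n+2)}\,\Pi_{n+2}\ell rF$, so
$[a^\dagger,b^\dagger]=0$ and $[a,b]=0$. Decomposing the symmetric
group into cosets shows that
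\[
ab^\dagger F=\ell^*\sum_{i=1}^{n+1}\sigma_i\cdots\sigma_n\,rF
\qquad\text{and}\qquad
b^\dagger aF=\ell^*\sum_{i=2}^{n+1}\sigma_i\cdots\sigma_n\,rF.
\]
Thus $[a,b^\dagger]F=\ell^*\sigma_1\cdots\sigma_nrF$, and similarly
$[b,a^\dagger]F=r^*\sigma_n\cdots\sigma_1\ell F$. As $\xi=j\xi$ and
$\eta=j\eta$, the adjoints of tensoring by $\xi$ on the left and by
$\eta$ on the right are obtained by tensoring and then applying $v^*$.
With $\varepsilon_i:=\sgn(t_i-s)$, it follows that
\begin{align*}
\bigl([a,b^\dagger]F\bigr)(t)&=\int_0^\infty h(s)g(s)\,
v_1^*c_2^{\varepsilon_1}\cdots c_{n+1}^{\varepsilon_n}
\bigl(\xi\otimes F(t)\otimes\eta\bigr)\rd s,\\
\bigl([b,a^\dagger]F\bigr)(t)&=\int_0^\infty h(s)g(s)\,
v_{n+1}^*c_n^{-\varepsilon_n}\cdots c_1^{-\varepsilon_1}
\bigl(\xi\otimes F(t)\otimes\eta\bigr)\rd s.
\end{align*}
These are equal, by \eqref{eqn:slide}. Hence $\phi(h,\xi)$ and
$\psi(g,\eta)$ commute on finite-particle vectors, and so their
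exponentials commute. The left fields commute with the right action of
$B$, and the right fields with the left action. Therefore the algebra
$M^r$ generated by the right action of $B$ and the unitaries
$e^{\I\psi(g,\eta)}$ lies in $M'$.

If $h_1$, \ldots, $h_n$ are supported in successive disjoint intervals
then, by \eqref{eqn:simplex},
\[
\phi(h_1,\eta_1)\cdots\phi(h_n,\eta_n)\Omega
=\psi(h_n,\eta_n)\cdots\psi(h_1,\eta_1)\Omega
=(h_1\otimes\cdots\otimes h_n)\,\eta_1\otimes\cdots\otimes\eta_n.
\]
Together with $B\Omega$, these vectors are total in $\F$. Thus $\Omega$
is cyclic for $M$ and for $M^r$, and so it is separating for $M$.

Finally, $\phi(h,\xi)\Omega=\psi(h,\xi)\Omega$, whence
$e^{\I\phi(h,\xi)}\Omega=e^{\I\psi(h,\xi)}\Omega$. Each generator $x$
of $M$ therefore has a partner $x^r\in M^r$ with $x\Omega=x^r\Omega$
and $x^*\Omega=(x^r)^*\Omega$. For all $y\in M$, it follows that
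$x^ry\Omega=yx\Omega$ and
\[
\langle\Omega,xy\Omega\rangle=\langle\Omega,x^ry\Omega\rangle
=\langle\Omega,yx\Omega\rangle.\qedhere
\]
\end{proof}

\begin{proposition}
The algebra $M$ is a \II\ factor.
\end{proposition}
\begin{proof}
Let $x$ be central in $M$ and write $x\Omega=(F_n)_{n\ge0}$. By
Proposition~\ref{prp:trace},
$e^{\I s\phi(h,\xi)}x\Omega=e^{\I s\psi(h,\xi)}x\Omega$ for all
$s\in\R$. Pairing with finite-particle vectors and differentiating at
$s=0$ gives
\begin{equation}\label{eqn:centre}
(a^\dagger-b^\dagger)F_n+(a-b)F_{n+2}=0\qquad\text{for all }n\ge0,
\end{equation}
where all four operators are formed from $(h,\xi)$.

Fix $T>0$, and let $h$ run through a weakly null sequence of real
functions with $|h|=1_{[0,T]}$. The second term in \eqref{eqn:centre}
tends to $0$ in norm, so the first does as well. By
\eqref{eqn:simplex}, the first term is $\sum_ih(t_i)D_i(t^i)$, where
\[
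D_i:=c_{i-1}\cdots c_1(\xi\otimes F_n)-c_i\cdots c_n(F_n\otimes\xi).
\]
If $i\ne k$ then $h(t_i)h(t_k)\to0$ in the weak$^*$ topology of
$L^\infty(\Delta_{n+1})$. The cross terms in the squared norm therefore
vanish in the limit, and
\[
\sum_{i=1}^{n+1}\int_{\Delta_{n+1}}1_{[0,T]}(t_i)\|D_i(t^i)\|^2\rd t=0.
\]
As $T$ is arbitrary, every $D_i$ is zero almost everywhere.

If $n\ge1$ then $D_1=D_2=0$ implies that
$c_1^2(\xi\otimes F_n)=\xi\otimes F_n$, so $\xi\otimes F_n=0$, by
Lemma~\ref{lem:braid}. This holds for all $\xi\in\X^\circ$, by
linearity, and the second identity in \eqref{eqn:basis} gives $F_n=0$.
Hence $x$ lies in the centre of $B$. The case $n=0$ shows that
$x\xi=\xi x$ for all $\xi\in\X^\circ$, so $x$ is a scalar. Thus $M$ is
a finite factor, and it is infinite dimensional because it contains
$B$.
\end{proof}

\begin{theorem}\label{thm:range}
There is an $E_0$-semigroup on $M$ with index $2\cos(\pi/m)$.
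Consequently, the set of values taken by Powers' index is exactly
\[
\{2\cos(\pi/m):m=2,3,4,\ldots\}\cup[2,\infty].
\]
Every value in $\{1\}\cup[2,\infty]$ is attained by a pure
$E_0$-semigroup on the hyperfinite \II\ factor.
\end{theorem}
\begin{proof}
Let $\Gamma_t$ shift every variable by $t$. This isometry of $\F$ fixes
$\Omega$, commutes with $B$ and satisfies
$\phi(\theta_th,\xi)\Gamma_t=\Gamma_t\phi(h,\xi)$. As $\Omega$ is a
separating trace vector, there is a trace-preserving endomorphism
$\alpha_t$ of $M$ which fixes $B$ and sends $e^{\I\phi(h,\xi)}$ to
$e^{\I\phi(\theta_th,\xi)}$. Since
$\alpha_t(x)\Omega=\Gamma_tx\Omega$, these endomorphisms form an
$E_0$-semigroup.

Splitting off the first variable in $L^2(\Delta_n;\X_n)$ gives
$H_\infty=L^2(B)$ and $K=\X\otimes_B\F$. Consider the formula for
$b^\dagger$ in \eqref{eqn:simplex}, with $\theta_th$ in place of $h$,
at a point whose first coordinate is $s<t$. The term with $i=1$
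vanishes, and the other terms do not involve $c_1$. Hence
$\psi(\theta_th,\xi)$ acts on the fibre at $s$ as
$1\otimes\psi(\theta_{t-s}h,\xi)$. The right action of $B$ also
involves only the second factor. By Proposition~\ref{prp:trace} and
Lemma~\ref{lem:recog}, $K^r=K$ and $\rho$ is the natural right action
of $M$ on $\X\otimes_BL^2(M)$.

By \eqref{eqn:basis}, this module is isomorphic to the range of the
projection $\bigl(\langle\xi_p,\xi_{p'}\rangle_B\bigr)_{p,p'}$ on a
finite direct sum of copies of $L^2(M)$. Therefore
\[
\ind\alpha=\sum_p\tau\bigl(\langle\xi_p,\xi_p\rangle_B\bigr)
=\sum_p\|\xi_p\|^2=\sum_p\|j\xi_p\|^2=d.
\]

This deals with $m\ge4$. The value $0$ is the index of any semigroup of
automorphisms, the values $1$ and $\infty$ are given by
Example~\ref{eg:clifford}, and those in $[2,\infty)$ are given by
Theorem~\ref{thm:car}. No others occur, by Theorem~\ref{thm:quant}.
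\end{proof}

\begin{remark}
The ingredients of this section have several sources. The operator $c$
is the Temperley--Lieb braiding, normalised as by Kauffman
\cite{Kau87}. Fock spaces whose exchange rule depends on the order of
the variables were studied by Liguori and Mintchev \cite{LiM95}, and
fields indexed by a bimodule appear in the work of Shlyakhtenko
\cite{Shl99}. The part played by a crossing symmetry such as
\eqref{eqn:slide}, in making left and right fields commute, was
identified for twisted Araki--Woods algebras by Correa da Silva and
Lechner \cite{CoL23}.

We have not determined whether the factors constructed in this section
are hyperfinite. Thus Theorem~\ref{thm:range} does not say which of the
values strictly between $1$ and $2$ occur on the hyperfinite factor.
\end{remark}

\end{document}
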